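\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[lem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\pr}{\mathrm{pr}}
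\newcommand{\an}[1]{\langle #1\rangle}

\title[Hilbert modular groups in degree two]{Hilbert modular groups and a congruence subgroup property in degree two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a totally real number field of degree $d\geq 3$. We prove that $\SL_2$ of the finite ad\`eles acts trivially on the direct limit of the second cohomology groups, with finite coefficients, of the congruence subgroups of $\SL_2(K)$. We deduce that for every ring $A$ of $S$-integers of $K$, including the ring of integers itself, $H_2(\SL_2(A),\Z)$ is isomorphic to $K_2(A)\oplus\Z^d$ away from the primes $2$, $3$ and $5$. This determines, away from the same primes, the largest central quotient of $K_2(2,A)$.
\end{abstract}
\maketitle

\section{Introduction}

Hutchinson \cite{hut:ge} attaches to a commutative ring $A$ a complex $Y(A)$ of unimodular rows, and identifies its fundamental group with $K_2(2,A)$ modulo symbols. His aim is to extend the calculation of the low-dimensional homology of $\SL_2$ from fields and local rings to rings of integers. For these rings even the Schur multiplier has been out of reach. If $A=\cO_S$ is a ring of $S$-integers in a number field $K$, the natural candidate for an answer is the exactness of the tame symbol sequence
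\begin{equation}\label{eq:tame}
0\to H_2(\SL_2(A),\Z)\to H_2(\SL_2(K),\Z)\to\bigoplus_{v\notin S}k(v)^\times\to 0 .
\end{equation}
This is proved in \cite{hut:h2} when $S$ contains a sufficiently large, unspecified, finite set of primes. Amorim, Picinini, Ramos and Verissimo \cite{aprv} prove right exactness under mild hypotheses; see also \cite{mrv} for $A=\Z[\frac1n]$. The difficulty is injectivity. It fails for $\Z[\frac1p]$ and for real quadratic rings of integers as soon as there are cusp forms.

The calculation of $H_1$ rests on Serre's congruence subgroup theorem \cite{serre}. In this article we prove an analogue in degree two. For a finite abelian group $\Lambda$ put
\[
\tH^i(\Lambda):=\varinjlim_\Gamma H^i(\Gamma,\Lambda),
\]
where $\Gamma$ runs over the congruence subgroups of $\SL_2(K)$. The group $\SL_2(\A)$ of finite ad\`elic points acts on this limit, and the centrality of the congruence kernel says that the action is trivial for $i=1$. Our main theorem (Theorem \ref{thm:main}) is that \emph{if $K$ is totally real of degree $d\geq3$, then the action is trivial for $i=2$}. There is no restriction on $\Lambda$. The statement is false for $d=2$.

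It follows (Theorem \ref{thm:schur}) that for these fields \eqref{eq:tame} is exact for \emph{every} $S$, after localizing at any prime $\ell\geq7$. The same holds at $\ell=3,5$, unless $A$ has a residue field of characteristic $\ell$ with $3$, $5$ or $9$ elements. In particular
\[
H_2\left(\SL_2(\cO_K),\Z[\tfrac1{30}]\right)\cong\left(K_2(\cO_K)\oplus\Z^d\right)\otimes\Z[\tfrac1{30}],
\]
so that the torsion in the Schur multiplier of a Hilbert modular group is measured by $\zeta_K(-1)$. We also determine, away from $30$, the largest central quotients of $K_2(2,A)$ and $\pi_1(Y(A))$ (Corollary \ref{cor:k2}). Furthermore, the second mod $\ell$ Betti number of a principal congruence subgroup is at most the number of primes dividing the level, plus a constant (Corollary \ref{cor:betti}).

The expectation that $H_2$ of such groups is governed by $K$-theory may be compared with the work of Calegari and Venkatesh \cite{cv} and, in the stable range, of Calegari \cite{cal}. Caraiani and Tamiozzo \cite{ct} prove that the \emph{generic} part of the torsion cohomology of Hilbert modular varieties vanishes below the middle degree, and Pan \cite{pan} studies $p$-adically completed cohomology in that range. The classes coming from $K_2$ are not generic, and we do not use these results.

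The proof has two halves. In Section \ref{sec:dense} we show that a class which is invariant at a set of primes of positive density is invariant everywhere. In degree one this follows the method of Prasad and Rapinchuk \cite{pr,rap}. In degree two we use a variant of Hutchinson's complex, together with a result on the unit equation which we prove by the circle method in an appendix. In Section \ref{sec:modp} we show that if some class is not invariant, then there is such a class which is invariant at a set of primes of positive density. This uses reduction modulo split primes, in the spirit of Ihara's lemma \cite{ribet}, and the description of supersingular divisors by Tian and Xiao \cite{tx}. The second half is the reason for our hypothesis on $K$. We prove nothing about fields with complex places, and we do not determine the $2$-primary part of the Schur multiplier.

\subsection{Notation and conventions}
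$K$ is a totally real field of degree $d\geq2$, with ring of integers $\cO$ and finite ad\`eles $\A$. We write $K_\infty^+$ for the totally positive part of $K_\infty=K\otimes\mathbb R$. A \emph{prime} $v$ is a finite place, with residue field $k(v)$. \emph{Density} means upper Dirichlet density. We put $\G=\SL_2(\A)$, $G_v=\SL_2(K_v)$ and $J_v=\SL_2(\cO_v)$.

We fix a prime number $\ell$. The letter $\Sigma$ denotes the set of primes above a finite set of prime numbers containing $2$, $3$ and $\ell$, and $G_\Sigma=\prod_{v\in\Sigma}G_v$. A superscript omits the indicated primes. Cohomology has coefficients in $\F_\ell$ unless we say otherwise, and is continuous for topological groups.

A module is \emph{trivial} if $G_\Sigma$ acts trivially on it. Since $G_\Sigma$ is perfect, \emph{an extension of trivial modules is trivial}. In particular, if $gm-m$ is $G_\Sigma$-invariant for all $g\in G_\Sigma$, then so is $m$. We use this constantly.

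\section{Cohomology at infinite level}

Let $\cG$ be a dense subgroup of a totally disconnected locally compact group $\mathbb H$. For an abelian group $\Lambda$, the limit $\tH^i=\varinjlim_U H^i(\cG\cap U,\Lambda)$ over compact open subgroups $U$ is a smooth $\mathbb H$-module.

\begin{lem}\label{lem:hs}
Let $i\geq 1$, and suppose that $\tH^q=0$ for $0<q<i$.
\begin{enumerate}
\item For each open subgroup $\cV$ of $\mathbb H$ there is a natural exact sequence
\[
0\to H^i(\cV,\Lambda)\to H^i(\cG\cap\cV,\Lambda)\to(\tH^i)^{\cV}\xrightarrow{\ \partial\ }H^{i+1}(\cV,\Lambda).
\]
\item Let $\Lambda=\F_\ell$, let $\mathbb H=G_\Sigma\times\mathbb H'$ and let $\cL\subset\mathbb H'$ be an open subgroup. Then the kernel and cokernel of
\[
\varinjlim_{U\subset G_\Sigma}H^i(\cG\cap(U\times\cL))\to(\tH^i)^{\cL}
\]
are trivial modules.
\end{enumerate}
\end{lem}
\begin{proof}
The complex $\varinjlim_U\mathrm{Map}(\cG^{\bullet+1}\times\mathbb H/U,\Lambda)^{\cG}$ consists of smoothly coinduced modules and has cohomology $\tH^\bullet$. By Shapiro's lemma its $\cV$-invariants compute $H^\bullet(\cG\cap\cV,\Lambda)$. The spectral sequence $H^p(\cV,\tH^q)\Rightarrow H^{p+q}(\cG\cap\cV,\Lambda)$ gives (1). For $q>0$ the groups $H^q(U)$ are finite and die on smaller open subgroups. Thus $\varinjlim_UH^j(U\times\cL)=H^j(\cL)$, and (2) follows.
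\end{proof}

From now on $\tH^i$ refers to $\SL_2(K)\subset\G$. By conjugation, the action of $\G$ extends to
\[
\G^\sharp:=\GL_2(K)\G=\{g\in\GL_2(\A)\mid\det g\in K^\times\},
\]
and $K^\times$ acts trivially. We recall Serre's theorem \cite{serre}: for every ring of $S$-integers of $K$, the congruence kernel of $\SL_2$ is trivial, and the principal congruence subgroups are generated by unipotent elements. Hence $\tH^1(\Lambda)=0$ for every torsion group $\Lambda$, and $\tH^2(\Lambda)$ is left exact in $\Lambda$.

\section{Classes fixed by a set of primes of positive density}\label{sec:dense}

\subsection{Admissible sets}
Let $\fn=8\prod_{v\in\Sigma}v$. The binomial series defines a continuous homomorphism $t\mapsto\sqrt t$ from $1+\fn\cO_\Sigma$ to $\cO_\Sigma^\times$.

Let $P$ be a set of non-associate, totally positive prime elements $\pi\equiv1\pmod\fn$. We call $P$ \emph{admissible} if the primes which they generate have positive density, and the ratios of the real conjugates of $\pi$ are bounded independently of $\pi$. The last condition can be arranged by multiplying by units. We identify $\pi$ with the prime it generates. Let $D\subset K^\times$ be the free abelian group generated by the products $\pi\pi'$ with $\pi,\pi'\in P$. For a nonzero ideal $\fm$ let $D_\fm=\{t\in D\mid t\equiv1\bmod\fm\}$.

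The following is proved in Appendix \ref{sec:circle}.

\begin{prop}\label{prop:unit}
Let $P$ be admissible. There is an open subgroup $V=\prod V_v$ of $\hat\cO^\times$ with the following properties, for every nonzero ideal $\fm$.
\begin{enumerate}
\item Every element of $V$ is congruent modulo $\fm$ to an element of $D$.
\item Let $\alpha_0,\alpha_1,\alpha_2\in K^\times$. Suppose that $\sum\alpha_iz_i=0$ has a solution in $(K_\infty^+)^3$ and a solution $(u_i)\in V^3$. Then it has a solution $(a_i)$ with $a_i/a_j\equiv u_i/u_j\pmod\fm$, in which the $a_i$ are products of equally many elements of $P$ prime to $\fm$.
\end{enumerate}
\end{prop}

For $\pi\in P$ let $\delta_\pi\in\G^\sharp$ be equal to the scalar $\sqrt\pi$ at $\Sigma$ and to $\diag(\pi,1)$ elsewhere. Let
\[
\cL=\{g\in\G^\sharp\mid\det g\in D,\ g_\Sigma=\sqrt{\det g},\ g_v\in\GL_2(\cO_v)\text{ for }v\notin\Sigma\cup P\}.
\]
This group commutes with $G_\Sigma$. It is generated by $\SL_2(\hat\cO^\Sigma)$, the groups $G_\pi$ and the elements $\delta_\pi\delta_{\pi'}$.

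\begin{thm}\label{thm:dense}
A class in $\tH^2$ which is fixed by $\cL$ is fixed by $G_\Sigma$.
\end{thm}

\subsection{A complex of vectors}
Let $\cG=\{\gamma\in\GL_2(K)\mid\det\gamma\in D\}/D$. A \emph{vertex} is a nonzero vector of $K^2$ up to multiplication by $D$. Let $\cX_n$ be the set of $(n+1)$-tuples of pairwise linearly independent vertices. Any finite set of vertices has a common neighbour, so the complex $\Z[\cX_\bullet]$ is a resolution of $\Z$.

An element of the stabilizer $\cG_x$ of a vertex has a unique representative which fixes the vector $x$. Its determinant defines a surjection $\det_x:\cG_x\to D$ with kernel $K$. The stabilizer of an edge $(x,y)$ consists of the elements
\[
h_{xy}(t):\ x\mapsto tx,\ y\mapsto y\qquad(t\in D).
\]
We have $\det_x h_{xy}(t)=t^{-1}$, $\det_yh_{xy}(t)=t$ and $h_{yx}(t)=h_{xy}(t)^{-1}$.

We need two families of subgroups of $\cG$. For $U\subset G_\Sigma$ compact and open, let $\Delta_U$ be the image of $\GL_2(K)\cap U\cL$, and put $N=\varinjlim_UH^2(\Delta_U)$. Let $\Gamma(\fm)$ be the image of the group of matrices with determinant in $D$ which lie in $\GL_2(\cO_v)$ for $v\notin P$ and are congruent to $1$ at the primes dividing $\fm$. Each $\Delta_U$ contains some $\Gamma(\fm)$. The eigenvalues of a matrix congruent to $1$ are congruent to $1$. So the subgroups $\Gamma(\fm)$ and all their conjugates meet $\cG_x$ inside $\det_x^{-1}(D_\fm)$.

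Finally, let $R=\prod_{v\in P}K_v\times\A^P$, with the product topology, and let $\bar D$ be the closure of the scalars $D$ in $\GL_2(R)$. By Proposition \ref{prop:unit} (1), $V\subset\bar D$. Let $\Omega$ be the closure of the image of $\cG$ in $\GL_2(R)/\bar D$. It receives a map from $\G$, and its open subgroups cut out the topology on $\cG$ defined by the $\Gamma(\fm)$. Let $C(\Omega)$ be the group of locally constant functions $\Omega\to\Q/\Z$. By Shapiro's lemma, a class on $\Gamma(\fm)$ defines a class in $H^2(\cG,C(\Omega))$. This in turn restricts to the expected element of
\[
H^2\big(\SL_2(\cO),C(\SL_2(\hat\cO))\big)=\tH^2(\Q/\Z).
\]

\subsection{Vertices}
\begin{lem}\label{lem:vertex}
Let $c\in N$ and $g\in G_\Sigma$. For suitable $\fm$, the restriction of $gc-c$ to $\Gamma(\fm)$ vanishes on the stabilizer of every vertex.
\end{lem}
\begin{proof}
Put $B_x(U,\fm)=\Delta_U\cap\det_x^{-1}(D_\fm)$. This is an extension of a group lying between $D_\fm$ and some $D_{\fm'}$ by an additive group $\fa_U\subset K$. If $U'$ is small enough then $\fa_{U'}\subset\ell\fa_U$, and this inclusion kills mod $\ell$ cohomology in positive degrees. Hence $\det_x$ induces an isomorphism
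\[
\varinjlim_{U,\fm}H^2(B_x(U,\fm))\cong\varinjlim_\fm H^2(D_\fm).
\]
Let $\beta_x(c)$ be the image of $c$ in the group on the right. Restricting to $h_{xy}(D_\fm)$, we see that $\beta_x(c)$ and $\beta_y(c)$ differ by the inversion of $D$. This acts trivially on $H^2(D_\fm)=\Hom(\wedge^2D_\fm,\F_\ell)$. So $\beta_x(c)$ does not depend on $x$, and is therefore unchanged when $c$ is conjugated by an element of $\SL_2(K)$. By strong approximation $gc$ is such a conjugate. Thus $c'=gc-c$ has $\beta_x(c')=0$ for all $x$.

Let $c'$ be defined on $\Delta_U$. This group has finitely many orbits on lines, and $B_x$ depends only on the line through $x$. Choose an open normal subgroup $U'$ of $U$, and an ideal $\fm$, such that $c'$ vanishes on $B_x(U',\fm)$ for representatives of these orbits. By conjugation it does so for all $x$. Now shrink $\fm$ so that $\Gamma(\fm)\subset\Delta_{U'}$.
\end{proof}

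\subsection{Edges}
We begin with a calculation in a tetrahedron. Let $x_0,\dots,x_3$ be pairwise independent vectors, and let $d_{ij}=\det(x_i,x_j)$. Below, $(i,j,k)$ is a cyclic permutation of $(0,1,2)$. The numbers $\alpha_i=d_{jk}d_{i3}$ have sum zero. Suppose that
\begin{equation}\label{eq:unit}
\alpha_0u_0+\alpha_1u_1+\alpha_2u_2=0 .
\end{equation}
Then there is a unique vector $x_3'$ with $\det(x_i,x_3')=u_id_{i3}$ for $i=0,1,2$. Put $\gamma_3=1$, and define $\gamma_k=\gamma_k(u)$ by
\[
\gamma_kx_i=u_jx_i,\qquad\gamma_kx_j=u_ix_j .
\]
Then $\gamma_kx_3=x_3'$ for $k=0,1,2$. So if all $u_i\in D$, then $\gamma_k$ carries the $k$th face of $(x_0,x_1,x_2,x_3)$ to the $k$th face of $(x_0,x_1,x_2,x_3')$, and in $\cG$ we have
\begin{equation}\label{eq:shear}
\gamma_3^{-1}\gamma_k=h_{x_ix_j}(u_j/u_i),\qquad\gamma_j^{-1}\gamma_k=h_{x_ix_3}(u_j/u_k).
\end{equation}

\begin{lem}\label{lem:edge}
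Let $\Gamma=\Gamma(\fm)$, and let $c\in H^2(\Gamma)$ vanish on every vertex stabilizer. Then the image of $c$ in $H^2(\cG,C(\Omega))$ is represented by a $\cG$-equivariant cocycle $f:\cX_2\to C(\Omega)$.
\end{lem}
\begin{proof}
Let $\tilde\Gamma$ be the central extension defined by $c$, and regard $\F_\ell$ as a subgroup of $\Q/\Z$. Choose splittings $s_x:\Gamma_x\to\tilde\Gamma$ which are permuted by conjugation. Put
\[
c_{xy}(t)=s_x(h_{xy}(t))-s_y(h_{xy}(t)).
\]
This is a character of a subgroup of $D$ containing some $D_{\fm'}$. We have $c_{xy}=c_{yx}=c_{\gamma x,\gamma y}$ for $\gamma\in\Gamma$. Let $\bar c_{xy}$ be its image in the divisible group $\mathcal D=\varinjlim_{\fm'}\Hom(D_{\fm'},\Q/\Z)$.

\emph{Step 1: a relation.} Take a tetrahedron, and write $c_{ij}$ for $c_{x_ix_j}$. Let $\fm_1$ be sufficiently divisible, and let $u_i\in D_{\fm_1}$ satisfy \eqref{eq:unit}. Then $\gamma_k\in\Gamma$. Choose lifts $\tilde\gamma_k\in\tilde\Gamma$. For distinct $m,r,s\in\{0,1,2,3\}$ let $e_m(r,s)$ be the central element by which $s_{x_m}(\gamma_r^{-1}\gamma_s)$ differs from $\tilde\gamma_r^{-1}\tilde\gamma_s$. It is antisymmetric in $r,s$. Since $s_{x_m}$ is a homomorphism,
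\[
e_i(j,k)+e_i(k,3)+e_i(3,j)=0,\qquad e_3(0,1)+e_3(1,2)+e_3(2,0)=0 .
\]
Add the three equations on the left and subtract the one on the right. Putting $b_i=c_{i3}+c_{jk}$ and using \eqref{eq:shear}, we obtain $\sum_ib_i(u_j/u_k)=0$. Now take $u_2=1$, $\chi_0=b_2-b_1$ and $\chi_1=b_0-b_2$. Then
\begin{equation}\label{eq:chi}
\chi_0(u_0)+\chi_1(u_1)=0\quad\text{if }u_0,u_1\in D_{\fm_1}\text{ and }\alpha_0u_0+\alpha_1u_1+\alpha_2=0.
\end{equation}

\emph{Step 2: $\bar b_1=\bar b_2$.} The group $D_{\fm_1}\cap\ker\chi_0\cap\ker\chi_1$ has finite index among the elements of $D$ prime to $\fm_1$. So there is an admissible subset $P'\subset P$ all of whose ratios lie in this group. Let $V'$ be the subgroup given by Proposition \ref{prop:unit} for $P'$. Choose $\fm_2\subset\fm_1$ such that the $\alpha_i$ are units away from $\fm_2$, and $V'$ contains all units congruent to $1$ modulo $\fm_2$.

Let $t\in D_{\fm_2}\cap\cO$. The equation $\alpha_0tz_0+\alpha_1z_1+\alpha_2z_2=0$ has the solution $(t^{-1},1,1)$ at the real places and at the primes not dividing $t$. At the primes dividing $t$ it has a solution in units with $z_0=z_2=1$. It therefore has a solution $(a_0,a_1,a_2)$ in products of equally many elements of $P'$. Applying \eqref{eq:chi} to $u_0=ta_0/a_2$ and $u_1=a_1/a_2$ gives $\chi_0(t)=0$. Such elements $t$ generate $D_{\fm_2}$, as one sees by multiplying by a power of the denominator. Thus $\bar\chi_0=0$.

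\emph{Step 3: changing the splittings.} By Step 2, $\bar c_{xz}-\bar c_{yz}$ does not depend on the common neighbour $z$ of $x$ and $y$. So it has the form $a_x-a_y$. Then $\bar c_{xy}-a_x-a_y$ is independent of $x$ and, by symmetry, of $y$. Since $\mathcal D$ is divisible, we may assume that $\bar c_{xy}=a_x+a_y$.

This determines the function $a$ up to a constant. Hence $a_{\gamma x}=a_x+\varphi(\gamma)$ for a homomorphism $\varphi:\Gamma\to\mathcal D$, which kills all vertex stabilizers. By Serre's theorem $\Gamma$ is generated by unipotent elements and the matrices $\diag(t,1)$, so $\varphi=0$. Represent the $a_x$ by characters of $D$, constant on $\Gamma$-orbits. Push $\tilde\Gamma$ out to $\Q/\Z$, and add $a_x\circ\det_x$ to $s_x$. After this change $\bar c_{xy}=0$ for every edge.

\emph{Step 4.} For a $\cG$-module $M$ consider the spectral sequence
\[
E_1^{p,q}=H^q(\cG,\mathrm{Map}(\cX_p,M))\Rightarrow H^{p+q}(\cG,M).
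\]
For $M=\mathrm{Map}(\cG/\Gamma,\Q/\Z)$, the class $c$ vanishes in $E_1^{0,2}$, and up to sign it is represented in $E_1^{1,1}$ by the family $(c_{xy})$. Fix an edge $e$. The space $\Omega$ is the disjoint union of the closures of the double cosets $\cG_e\gamma\Gamma$, which are open, and $C(\Omega)$ is the corresponding product. On each double coset we have one character $c_{xy}$, which vanishes on some $D_{\fm'}$. Its class dies when we pass, on this double coset, to functions of level $\Gamma(\fm\fm')$. So $(c_{xy})$ maps to zero in $E_1^{1,1}$ for $M=C(\Omega)$. The image of $c$ therefore comes from $E_2^{2,0}$.
\end{proof}

\subsection{Triangles}
\begin{lem}\label{lem:triangle}
Let $f:\cX_2\to C(\Omega)$ be an equivariant cocycle. Its class in $\tH^2(\Q/\Z)$ is fixed by $G_\Sigma$.
\end{lem}
\begin{proof}
Write $f(x;\omega)$ for the values of $f$, so that $f(\gamma x;\gamma\omega)=f(x;\omega)$. Fix $w\in\Sigma$ and a torsion-free open subgroup $T$ of $V_w$. Let $T^n$ denote its subgroup of $n$th powers, which is open. Say that a tuple $y=(y_i)$ in $K_w^2$ is \emph{close} to a pairwise independent tuple $x=(x_i)$ in $K^2$ if
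\[
\det(y_i,y_j)/\det(x_i,x_j)\in T^4\quad\text{for }i\neq j.
\]
For close triples, we can rescale the $y_i$ by elements of $T^2$ so that the three determinants agree. So there is a unique $h\in G_w$ with $hx_i\in Ty_i$ for all $i$. Put
\[
\tilde f(x,y;\omega)=f(x;h^{-1}\omega).
\]

We claim that $\tilde f$ satisfies the cocycle identity on close quadruples. Let $h_k$ be the element attached to the $k$th face. Replace $(y,\omega)$ by $(h_3^{-1}y,h_3^{-1}\omega)$ and rescale the $y_i$ by elements of $T^2$. We may then assume that $y_i=x_i$ and $\det(x_i,y_3)=u_id_{i3}$ for $i\leq2$, where $u_i\in T^2$ and $u_2=1$. The $u_i$ satisfy \eqref{eq:unit}, and $h_k=\gamma_k(u)/\sqrt{u_iu_j}$ for $k\leq2$.

By Proposition \ref{prop:unit} (2) there are solutions $u^{(n)}\in D^3$ of \eqref{eq:unit} which converge to $u$ at $w$, and to $(1,1,1)$ at every other prime. Since $T\subset\bar D$, the elements $\gamma_k(u^{(n)})$ converge to $h_k$ in $\Omega$. Let $x^{[k]}$ be the $k$th face of $x$. The cocycle identity for $f$ on the tetrahedron $(x_0,x_1,x_2,x_3')$ defined by $u^{(n)}$ reads
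\[
\sum_k(-1)^kf\big(x^{[k]};\gamma_k(u^{(n)})^{-1}\omega\big)=0 .
\]
As $f$ is locally constant in $\omega$, the claim follows by taking $n$ large.

Now let $g\in G_w$ be unipotent. For $\kappa\in\SL_2(\hat\cO)$ put $g_\kappa=\kappa_wg\kappa_w^{-1}$. Let $\cX_\bullet(\kappa)$ be the complex of tuples $((x_i,\epsilon_i))_i$, with $x_i\in K^2$ pairwise independent and $\epsilon_i\in\{0,1\}$, such that $(g_\kappa^{-\epsilon_i}x_i)$ is close to $(x_i)$. This complex is acyclic. Indeed, write $g_\kappa^{-1}z=z+a\det(e,z)e$. If $x\in K^2$ is generic and near enough to $e$ at $w$, then for finitely many given $x_i$ we have
\[
\frac{\det(x,g_\kappa^{-1}x_i)}{\det(x,x_i)}=1+a\,\frac{\det(e,x_i)\det(x,e)}{\det(x,x_i)}\in T^4 .
\]
So $(x,0)$ is a common neighbour of any given finite set of vertices.

For a tuple $s$, the set $O_s=\{\kappa\mid s\in\cX_\bullet(\kappa)\}$ is open and closed. The groups $\bigoplus_sC(O_s,\Z)$ thus form an augmented complex of projective modules over the ring $C(\SL_2(\hat\cO),\Z)$. It is exact on stalks, hence contractible. Dually, the groups $\prod_sC(O_s,\Q/\Z)$ form a resolution of the $\SL_2(\cO)$-module $C(\SL_2(\hat\cO))$.

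The function $\tilde f((x_i),(g_\kappa^{-\epsilon_i}x_i);\kappa)$ is an invariant $2$-cocycle of this resolution. Its restrictions to the subcomplexes $\epsilon=0$ and $\epsilon=1$ are $f(x;\kappa)$ and $f(x;\kappa g)$. Both restriction maps are maps of resolutions, so these two cocycles have the same class. Thus $g$ fixes the class of $f$. Such elements $g$ generate $G_\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Apply Lemma \ref{lem:hs} (2) to $\cG\subset\{g\in\G^\sharp\mid\det g\in D\}/D$. The ambient group contains $\G$ as an open subgroup, so the groups $\tH^i$ are unchanged. We find that $N\to(\tH^2)^{\cL}$ has trivial cokernel. Now $\tH^2$ embeds in $\tH^2(\Q/\Z)$. By Lemmas \ref{lem:vertex}--\ref{lem:triangle}, the image of $gc-c$ is invariant for all $c\in N$ and $g\in G_\Sigma$. So the image of $N$ is a trivial module, and hence so is $(\tH^2)^\cL$.
\end{proof}

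\subsection{Quaternion algebras in degree one}
Let $B$ be a quaternion algebra over $K$ which is split at $\Sigma$ and at some real place. Let $B^1$ be its norm one group, and let $\tH^1_B$ be the limit attached to $B^1(K)\subset B^1(\A)$.

\begin{lem}\label{lem:deg1}
Let $P$ be a set of primes of density $\delta>0$, disjoint from $\Sigma$. A class in $\tH^1_B$ which is fixed by $B^1(K_v)$ for all $v\in P$ is fixed by $G_\Sigma$.
\end{lem}
\begin{proof}
Choose a sequence $s\to1^+$ which realizes the density of $P$, and along which
\[
a_\psi=\lim\ \sum_{v\in P}\psi(v)Nv^{-s}\Big/\log\frac1{s-1}
\]
exists for every quadratic Hecke character $\psi$. By Bessel's inequality $\sum a_\psi^2<\infty$. So for all but finitely many quadratic extensions $L/K$, the primes of $L$ above $P$ have density at least $\delta/2$. For these $L$, class field theory and Chebotarev's theorem show that the closure of $L^\times$ in the finite id\`eles of $L$ away from $P$ has index at most $2/\delta$. Put $m=\lfloor2/\delta\rfloor!$. Choose a prime $u\notin\Sigma$ which is unramified in all the exceptional fields $L$, and remove it from $P$.

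By Lemma \ref{lem:hs} (2), it suffices to treat the class of a homomorphism $\chi:B^1(K)\cap\mathcal U\to\F_\ell$, where $\mathcal U$ is compact and open in $B^1(\A^P)$. Let $w\in\Sigma$, let $g_0\in G_w$ be regular semisimple and let $g=g_0^m$. On $B^1(K)\cap\mathcal U\cap g\mathcal Ug^{-1}$, the class $g\chi-\chi$ is given by
\[
\gamma\mapsto\chi(t^{-1}\gamma t)-\chi(\gamma),\qquad\text{for any }t\in B^1(K)\cap g\mathcal U.
\]
Consider those $\gamma$ such that $K_u[\gamma]$ is a ramified field and $K_w[\gamma]$ contains an element $g_1$ of norm one with $g_1^m\in g\mathcal U$. They include all rational points of a nonempty open subset of $\mathcal U\cap g\mathcal Ug^{-1}$. For such $\gamma$ the field $L=K(\gamma)$ is not exceptional. Write $g_1=z/\bar z$. Approximate the id\`ele which is $z^m$ at $w$, and $1$ elsewhere, by $l\in L^\times$. Then $t=l/\bar l$ lies in $g\mathcal U$ and commutes with $\gamma$.

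So $g\chi-\chi$ vanishes on a coset of a congruence subgroup, and hence on that subgroup. The elements $g$ generate $G_w$.
\end{proof}

\section{Reduction modulo split primes}\label{sec:modp}

In this section $d\geq3$.

\subsection{Two towers of Shimura varieties}
We use two towers $(X_U)$ of varieties, of dimension $n$. In each, the level $U$ shrinks at $\Sigma$ and is fixed elsewhere, and $G_\Sigma$ acts.

\begin{itemize}
\item[(H)] $X_U$ is the Hilbert modular variety of $\SL_2(K)\cap(U\times\SL_2(\hat\cO^\Sigma))$. It classifies polarized abelian varieties with real multiplication and symplectic level structure. Here $n=d$, and we put $i=2$.
\item[(Q)] Let $B$ be a quaternion algebra ramified at exactly one real place and one prime outside $\Sigma$. Choose an imaginary quadratic field $E_0$ such that $B\otimes E_0$ is a division algebra. Then $X_U$ is the associated unitary Shimura variety of PEL type, whose derived group is $B^1$ (\cite[\S6]{del}, \cite[\S2]{car}). It is projective, $n=d-1$, and we put $i=1$.
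\end{itemize}

Thus $i<n$ in both cases. Let $\mathcal H=\varinjlim_UH^i(X_U)$, and let $\widetilde{\mathcal H}$ be the corresponding limit over all levels. In case (H) this is $\tH^2$. The kernel of $\mathcal H\to\widetilde{\mathcal H}$ is a trivial module. In case (H) this is Lemma \ref{lem:hs}. In case (Q) it follows from inflation--restriction, since $G_\Sigma$ preserves connected components by strong approximation.

Let $p$ be a large prime number which splits completely in $K$, and in case (Q) also in $E_0$. In case (H) we assume further that every $v\mid p$ has a totally positive generator $\pi\equiv1\pmod\fn$. The set of these $p$ has positive density. Fix an isomorphism $\mathbb C\cong\bar\Q_p$. We recall the following standard facts, all of which are compatible with $G_\Sigma$ (see \cite{rapo,chai,stamm} for (H), and \cite{kot,car} for (Q)).

\begin{enumerate}
\item $X_U$ has a smooth model over $W(\bar\F_p)$, whose special fibre $\bar X$ has the same cohomology as $X_U$. The universal abelian scheme gives $n$ one-dimensional $p$-divisible groups $\mathcal P_v$ of height two, indexed by $n$ of the primes $v\mid p$. By the Serre--Tate theorem, deforming a point is the same as deforming these groups.
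\item Let $Z_v\subset\bar X$ be the locus where $\mathcal P_v$ is supersingular. The union $Z$ of the $Z_v$ is the zero locus of the Hasse invariant. This is a section of an ample line bundle on the minimal compactification $\bar X^*$, and it does not vanish at the cusps.
\item The scheme $X_0(v)$ of subgroups of order $p$ of $\mathcal P_v$ is semistable. It has two projections $\pr_1,\pr_2$ to $X_U$, the second given by dividing by the subgroup. There is a specialization map from the cohomology of its special fibre $\bar X_0(v)$ to that of its generic fibre, compatible with both projections. In the non-proper case see \cite[Corollary 4.6]{ls}.
\item Dividing by the kernel of Frobenius of $\mathcal P_v$ defines a universal homeomorphism $F_v$ of $\bar X$. Dividing by $\mathcal P_v[p]$ defines an automorphism $C_v$. These maps commute with one another and preserve each $Z_{v'}$. On $Z_v$ we have $F_v^2=C_v$.
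\item $\bar X_0(v)$ is the union of two copies of $\bar X$ meeting along $Z_v$. The pair $(\pr_1,\pr_2)$ restricts to $(1,F_v)$ on one copy and to $(F_v,C_v)$ on the other.
\end{enumerate}

In case (H), after an isogeny of degree $p$ we divide the polarization by $\pi$ and the level structure by $\sqrt\pi$. With this convention $C_v=1$. The images in $\tH^2$ of $\pr_1^*c$ and $\pr_2^*c$ are then $c$ and $\delta_\pi c$, for a suitable choice of the Iwahori subgroup at $v$.

\subsection{Partial Frobenius}
Fix a level $U$. Let $\cF$ be the image of $H^i(X_U)$ in $\widetilde{\mathcal H}/\widetilde{\mathcal H}^{G_\Sigma}$. This finite group does not depend on $p$.

\begin{lem}\label{lem:frob}
Suppose that $\cF\neq0$, and that the limit of $H^{i-1}(Z_v)$ over the tower is a trivial module for each $v$. Then there are $v\mid p$ and nonzero $c,c'\in\cF$ such that $\pr_1^*c=\pr_2^*c'$ in $\widetilde{\mathcal H}/\widetilde{\mathcal H}^{G_\Sigma}$.
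\end{lem}
\begin{proof}
The variety $\bar X^*\setminus Z$ is affine. Let $j$ be the inclusion of $\bar X\setminus Z$ in it. Since $Z$ misses the cusps,
\[
H^i(\bar X,Z)=H^i_c(\bar X^*\setminus Z,Rj_*\F_\ell).
\]
This is dual to $H^{2n-i}(\bar X^*\setminus Z,j_!\F_\ell)$, which is zero by Artin's vanishing theorem. So $H^i(\bar X)\to H^i(Z)$ is injective.

The operator $\prod_v(F_v^2-C_v)$ kills the cohomology of every intersection of the divisors $Z_v$. By the Mayer--Vietoris spectral sequence it is nilpotent on $H^i(Z)$, and hence on $H^i(\bar X)$. The operators $F_v$ and $C_v$ commute with $G_\Sigma$, so they act on the image of $H^i(X_U)$ in $\mathcal H/\mathcal H^{G_\Sigma}$, which is $\cF$. Thus for some $v$ there is a nonzero $c'\in\cF$ with $F_v^2c'=C_vc'$. Put $c=F_vc'$, which is nonzero.

Lift $c$ and $c'$ to $H^i(\bar X)$, and let $b=\pr_1^*c-\pr_2^*c'\in H^i(\bar X_0(v))$. Its restrictions to the two copies of $\bar X$ are $c-F_vc'$ and $F_vc-C_vc'$, and both are $G_\Sigma$-invariant in the tower. The sequence
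\[
H^{i-1}(Z_v)\to H^i(\bar X_0(v))\to H^i(\bar X)^2
\]
is exact, and in the limit the first term is a trivial module. So $b$ is invariant. Now specialize to the generic fibre.
\end{proof}

\begin{prop}\label{prop:quat}
For $B$ as in \textup{(Q)}, the module $\tH^1_B$ is trivial.
\end{prop}
\begin{proof}
We first show that in case (Q) each connected component of $\bar X$ contains at most one connected component of $Z_v$. Otherwise (5) and the Mayer--Vietoris sequence would give $H^1(\bar X_0(v),\Q_\ell)\neq0$. Since $X_0(v)$ is proper and semistable, this group injects into $H^1$ of the generic fibre. But an irreducible cocompact lattice in $\SL_2(\mathbb R)^n$ has first Betti number zero when $n\geq2$ \cite{ms}. It follows that $H^0(Z_v)$ is a quotient of $H^0(\bar X)$, and so its limit is a trivial module.

Suppose that $\cF\neq0$ for some level. For each $p$, Lemma \ref{lem:frob} gives $v\mid p$ and a nonzero $c\in\cF$ fixed by two adjacent maximal compact subgroups of $B^1(K_v)$. So $c$ is fixed by $B^1(K_v)$. As $\cF$ is finite, a single $c$ occurs for a set $P$ of primes $v$ of positive density.

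Lift $c$ to $\widetilde{\mathcal H}$. For $g\in G_\Sigma$, the class $gc-c$ is fixed by $B^1(K_v)$ for all $v\in P$. On each connected component of the full tower the limit of $H^1$ is $\tH_B^1$. So $gc-c$ is invariant by Lemma \ref{lem:deg1}. Then $c$ is invariant, a contradiction. Hence $\widetilde{\mathcal H}$ is trivial, and so is its quotient $\tH^1_B$.
\end{proof}

\subsection{Proof of the main theorem}
\begin{thm}\label{thm:main}
Let $K$ be totally real of degree at least $3$. Then $\SL_2(\A)$ acts trivially on $\tH^2(\Lambda)$, for every torsion abelian group $\Lambda$.
\end{thm}
\begin{proof}
Congruence subgroups are of type $\mathrm{FP}_\infty$, so we may take $\Lambda$ finite. By left exactness we may take $\Lambda=\F_\ell$. Any given class comes from the tower (H) for all large $\Sigma$, and is fixed by an open subgroup of $\G$. So it is enough to prove that $\cF=0$ in case (H), for all $\Sigma$ and $U$.

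We use the following case of \cite[\S1.3 and Theorem 5.2]{tx}. Let $p$ be odd and completely split. In the Shimura variety of $\GL_2$ over $\bar\F_p$, the divisor $Z_v$ is isomorphic, compatibly with prime-to-$p$ Hecke operators, to the special fibre of a smooth proper model of the Shimura variety of $B^\times$. Here $B$ is ramified at $v$ and at the real place corresponding to $v$, and the level at $p$ is maximal.

By smooth proper base change, Proposition \ref{prop:quat} and Lemma \ref{lem:hs} (2), the group $G_\Sigma$ acts trivially on the limit of $H^1$ of these divisors over all prime-to-$p$ levels. It also acts trivially on the limit of $H^0$. At infinite prime-to-$p$ level, the connected Hilbert modular variety is a component of the Shimura variety of $\GL_2$. So by inflation--restriction the limit of $H^1(Z_v)$ over the tower (H) is a trivial module, and Lemma \ref{lem:frob} applies.

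Suppose that $\cF\neq0$. As $\cF$ is finite, there are nonzero $c,c'\in\cF$ and an admissible set $P$ such that $c=\delta_\pi c'$ for all $\pi\in P$. Then $c$ is fixed by $J_\pi$ and by $\delta_\pi J_\pi\delta_\pi^{-1}$, hence by $G_\pi$, and the same holds for $c'$. Now $\pi^{-1}\delta_\pi^2$ lies in $G_\pi\SL_2(\hat\cO^\Sigma)$. Thus $\delta_\pi c=c'$, and so $\delta_\pi\delta_{\pi'}c=c$ for all $\pi,\pi'\in P$. Therefore $c$ is fixed by $\cL$.

Lift $c$ to $\tH^2$. For $g\in G_\Sigma$ the class $gc-c$ is fixed by $\cL$, and hence by $G_\Sigma$, by Theorem \ref{thm:dense}. So $c$ is invariant, a contradiction.
\end{proof}

\begin{cor}\label{cor:betti}
Let $\omega(\fa)$ be the number of primes dividing the ideal $\fa$. Then the principal congruence subgroups satisfy
\[
\dim H^2(\SL_2(\cO,\fa),\F_\ell)\leq\omega(\fa)+O_{K,\ell}(1).
\]
\end{cor}
\begin{proof}
Let $U=\SL_2(\hat\cO,\fa)$. For almost all $v$ we have $H^1(J_v)=H^2(J_v)=0$ and $\dim H^3(J_v)\leq1$. For $v\mid\fa$ the group $U_v$ is pro-$p$, and is uniform when the level at $v$ is deep. So $H^2(U)$ has bounded dimension, and the kernel of $H^3(\SL_2(\hat\cO))\to H^3(U)$ has dimension at most $\omega(\fa)+O(1)$. By Theorem \ref{thm:main}, the map $\partial:\tH^2\to H^3(\SL_2(\hat\cO))$ is defined on all of $\tH^2$, and its kernel is finite. Now apply Lemma \ref{lem:hs} (1) to $U$.
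\end{proof}

\section{Application: The Schur multiplier of $\SL_2(\cO_S)$}

In this section $d\geq3$, the prime $\ell$ is odd, and cohomology has coefficients in $\Lambda=\Q_\ell/\Z_\ell$.

We recall that $H_2(\SL_2(K),\Z)=K_2(2,K)$ is an extension of $K_2(K)$ by $I^3(K)\cong\Z^d$ (see \cite{hut:h2}). The matrix $\diag(t,1)$ acts trivially on $K_2(K)$, and through the signs of $t$ on $\Z^d$. In particular, totally positive $t$ act trivially on $H^2(\SL_2(K))$.

\subsection{Local calculations}
Write $G_v=J_v*_{I_v}J_v'$, where $I_v$ is an Iwahori subgroup.

\begin{lem}\label{lem:local}
Suppose that $v\nmid\ell$ or that $|k(v)|\notin\{3,5,9\}$.
\begin{enumerate}
\item $H^1(J_v)=0$, and $H^2(G_v)\to H^2(J_v)$ is surjective with kernel isomorphic to $\Hom(k(v)^\times,\Lambda)$.
\item $H^3(G_v)\to H^3(J_v)\oplus H^3(J_v')$ is injective.
\item If $v\nmid\ell$, then $H^2(J_v)=H^2(I_v)=0$, and $\diag(u,1)$ acts trivially on $H^3(G_v)$ for $u\in\cO_v^\times$.
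\end{enumerate}
\end{lem}
\begin{proof}
Let $q=|k(v)|$. The abelianizations give $H^1(J_v)=0$ and $H^1(I_v)=\Hom(k(v)^\times,\Lambda)$. So (1) and (2) follow from the Mayer--Vietoris sequence once we know that $H^2(J_v)\cong H^2(I_v)$.

If $v\nmid\ell$, the Sylow $\ell$-subgroups are cyclic, and both groups vanish. Such a subgroup of $\SL_2(k(v))$ is centralized by a torus of $\GL_2(k(v))$ on which the determinant is surjective. This gives (3).

If $v\mid\ell$, the permutation module $\Z_\ell[J_v/I_v]$ is the sum of $\Z_\ell$ and the Steinberg lattice, which is projective for $\SL_2(k(v))$. So it suffices to show that the Steinberg module, of dimension $q$, is not a composition factor of $H^2(\SL_2(\cO_v,v),\F_\ell)$. Use the congruence filtration. Over $\bar\F_\ell$, every composition factor occurs in a tensor product of at most two Frobenius twists of the adjoint representation. It therefore has dimension at most $9$, and at most $5$ when $q=7$.
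\end{proof}

Since $H^1(G_v)=0$ for all $v$, the K\"unneth formula and passage to the limit give
\[
H^2(\G)=\prod_vH^2(G_v),\qquad H^3(\G)\subset\prod_vH^3(G_v).
\]
By Theorem \ref{thm:main} and Lemma \ref{lem:hs} we have an exact sequence
\begin{equation}\label{eq:four}
0\to H^2(\G)\to H^2(\SL_2(K))\to\tH^2\xrightarrow{(\partial_v)}\prod_vH^3(G_v).
\end{equation}
It is equivariant for $K^\times/K^{\times2}$, acting through the matrices $\diag(t,1)$. Totally positive elements are dense in $K_v^\times$, so $K^\times$ acts trivially on $H^2(\G)$.

\begin{lem}\label{lem:t}
Let $t\in K^\times$ be totally positive, and a square at the primes above $\ell$. Then $t$ acts trivially on $\tH^2$.
\end{lem}
\begin{proof}
By \eqref{eq:four} and Lemma \ref{lem:local} (3), the $(-1)$-eigenspace of $t$ embeds in the sum of the $(-1)$-eigenspaces in $H^3(G_v)$, over the primes with $v(t)$ odd. On these summands $K^\times$ acts by the distinct characters $(-1)^{v(\cdot)}$. So if the lemma fails, there are a prime $v\nmid\ell$ and a nonzero $c\in\tH^2$ on which $K^\times$ acts by $(-1)^{v(\cdot)}$, with $\partial c$ supported at $v$.

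Let $A$ be the localization of $\cO$ at $v$, with maximal ideal $\mathfrak p=(\varpi)$. Put $\Gamma_0=\SL_2(K)\cap I_v$ and $W=\left(\begin{smallmatrix}0&1\\\varpi&0\end{smallmatrix}\right)$. The element $W$ acts on $H^3(I_v)=H^3(k(v)^\times)$ through inversion, hence trivially. So $\partial_vc$ vanishes on $I_v$. By Lemma \ref{lem:hs}, $c$ lifts to $\tilde c\in H^2(\Gamma_0)$, uniquely up to $H^2(\G^v)$. Choose the lift with $W\tilde c=-\tilde c$. It is unique, and hence it is fixed by $\diag(\epsilon,1)$ for all $\epsilon\in A^\times$. We will show that $\tilde c=0$, using identities of the type in \cite{ds}.

The restriction of $\tilde c$ to the diagonal torus $T\cong A^\times$ is zero, since $W$ acts trivially on $H^2(T)$. Choose a splitting $h$ of the extension $\tilde c$ over $T$. For $j>0$, the element $\ell\in A^\times$ acts on the $j$th cohomology of a root subgroup by $\ell^{\pm2j}$. So the two triangular subgroups have the same cohomology as $T$, and $h$ extends uniquely to each of them. Let $x(a)$, for $a\in A$, and $y(b)$, for $b\in\mathfrak p$, be the resulting lifts of the elementary matrices. Define $\an{a,b}\in\Lambda$ by
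\[
x(a)y(b)=\an{a,b}\,y(b/u)h(u)x(a/u),\qquad u=1+ab.
\]
Invariance under $\diag(\epsilon,1)$ gives $\an{\epsilon a,\epsilon^{-1}b}=\an{a,b}+\chi_\epsilon(u)$, where $\chi_\epsilon$ is a character of $1+\mathfrak p$. The map $\epsilon\mapsto\chi_\epsilon$ is a homomorphism, and it kills squares because they act by inner automorphisms. As $\ell$ is odd, $\chi_\epsilon=0$. Expanding $x(a')x(a)y(b)$ now gives
\[
\an{a+a',b}=\an{a,b}+\an{a'/u,b}.
\]
Thus for fixed $b\neq0$, the symbol $\an{a,b}$ is a character of $1+ab\in1+bA$. Symmetrically, $\chi(1+b):=\an{1,b}$ is a character of $1+\mathfrak p$.

We have $\an{a,b}=\chi(1+ab)$ when $a$ is a unit. The corresponding elements generate $1+bA$, so this holds for all $a$. Extend $\chi$ to $A^\times$ and absorb it in $h$. Then all $\an{a,b}$ vanish, and the elements $y(b)h(u)x(a)$ form a subgroup which splits the extension.
\end{proof}

\subsection{The tame symbol sequence}
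Let $S$ be a finite set of primes, possibly empty, and let $A=\cO_S$. Call an odd prime $\ell$ \emph{good} for $A$ if $A$ has no residue field of characteristic $\ell$ with $3$, $5$ or $9$ elements. Every $\ell\geq7$ is good.

\begin{thm}\label{thm:schur}
Let $K$ be totally real of degree $d\geq3$, and let $\ell$ be good for $A=\cO_S$. Then \eqref{eq:tame} is exact after tensoring with $\Z_{(\ell)}$, and
\[
H_2(\SL_2(A),\Z_{(\ell)})\cong\left(K_2(A)\oplus\Z^d\right)\otimes\Z_{(\ell)}.
\]
\end{thm}
\begin{proof}
Let $\G_S=\prod_{v\in S}G_v\times\prod_{v\notin S}J_v$. We compare \eqref{eq:four} with the exact sequence
\[
0\to H^2(\G_S)\to H^2(\SL_2(A))\to\tH^2\to H^3(\G_S).
\]
Let $c\in\tH^2$ come from $\SL_2(A)$. Then $\partial_vc=0$ for $v\in S$, and $\partial_vc$ vanishes on $J_v$ for $v\notin S$. We claim that in the latter case it also vanishes on $J_v'$. If $v\mid\ell$, this holds because $I_v$ has index prime to $\ell$ in $J_v'$. If $v\nmid\ell$, apply Lemma \ref{lem:t} to an element $t$ with $v(t)=1$. By Lemma \ref{lem:local} (2) we conclude that $\partial c=0$. So $c$ comes from $\SL_2(K)$.

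By Lemma \ref{lem:local} (1), the map $H^2(\G)\to H^2(\G_S)$ is surjective. Hence so is $H^2(\SL_2(K))\to H^2(\SL_2(A))$, and the two maps have the same kernel. The local factor of this kernel at $v\notin S$ has the order of $\Hom(k(v)^\times,\Lambda)$. It contains the characters of the tame symbol at $v$, so it consists of them. Dualizing gives the exactness of \eqref{eq:tame}.

Away from $2$, the group $K_2(2,K)$ is the direct sum of its eigenspaces $K_2(K)$ and $\Z^d$ under $\diag(-1,1)$. The kernel of the tame symbols on $K_2(K)$ is $K_2(A)$. This gives the last statement.
\end{proof}

\begin{exa}
The odd part of the Birch--Tate conjecture is a theorem of Wiles \cite{wiles}. So at every good prime, the torsion subgroup of $H_2(\SL_2(\cO_S),\Z)$ has the same order as
\[
w_2(K)\,|\zeta_K(-1)|\prod_{v\in S}(Nv-1).
\]
For $K=\Q(\cos\frac{2\pi}{11})$ we have $w_2(K)=264$ and $\zeta_K(-1)=-20/33$. The primes $3$ and $5$ are inert, so all odd primes are good. Thus
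\[
H_2(\SL_2(\cO),\Z[\tfrac12])\cong\Z[\tfrac12]^5\oplus\Z/5 .
\]
\end{exa}

\subsection{The group $K_2(2,A)$ and the complex of unimodular rows}
Recall from \cite{hut:ge} that $\pi_1(Y(A))\cong K_2(2,A)/C(2,A)$, where $C(2,A)$ is the central subgroup of $\St(2,A)$ generated by the symbols. Let $m$ be the product of $2$ and the odd primes which are not good for $A$. Thus $m$ divides $30$.

\begin{cor}\label{cor:k2}
Let $I$ be the ideal of $A=\cO_S$ generated by the elements $u^2-1$, for $u\in A^\times$. After inverting $m$ there is an exact sequence
\[
0\to K_2(A)\oplus\Z^d\to\frac{K_2(2,A)}{[\St(2,A),K_2(2,A)]}\to A/I\to0.
\]
The largest quotient of $\pi_1(Y(A))$ which is central in $\St(2,A)/C(2,A)$ is the middle term modulo symbols.
\end{cor}
\begin{proof}
Since $\SL_2(A)$ is generated by elementary matrices \cite{vas}, we have the five-term homology sequence of the extension $\St(2,A)\to\SL_2(A)$. The map $H_2(\St(2,A),\Z)\to H_2(\SL_2(K),\Z)$ factors through $H_2(\St(2,K),\Z)=0$. So, by Theorem \ref{thm:schur}, the map to $H_2(\SL_2(A),\Z[\frac1m])$ is zero. The defining relations give $\St(2,A)^{\mathrm{ab}}\cong A/I$. Finally $H_1(\SL_2(A),\Z[\frac1m])=0$, by Serre's theorem and Lemma \ref{lem:local} (1).
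\end{proof}

\appendix
\section{The unit equation in a set of primes of positive density}\label{sec:circle}

We prove Proposition \ref{prop:unit}. The argument is Vinogradov's bilinear method, with the major arcs treated by comparison with the set of all prime elements.

There are a compact box $\mathcal B\subset K_\infty^+$ and an unbounded sequence of values of $X$ such that $|P\cap X\mathcal B|\gg X^d/L$, where $L=\log X$. Let $\mu$ be the uniform probability measure on $P\cap X\mathcal B$. Let $\sigma$ give mass $X^{-d}\log N\pi$ to every prime element $\pi\in X\mathcal B$. Then $\mu\leq C\sigma$ for a constant $C$. We write $*$ for multiplicative convolution. We regard $\mu^{*k}$ and $\sigma^{*k}$ also as measures on $\mathcal A=K_\infty\times\hat\cO$, through the map $a\mapsto(a/X^k,a)$.

We use Mitsui's prime number theorem (\cite{mit}; see also \cite[\S1.2]{kai}). Let $\lambda$ be a suitable multiple of the product of Lebesgue measure on $\mathcal B$ and Haar measure on $\hat\cO^\times$. The theorem says that for every $M$, the measures $\sigma$ and $\lambda$ agree up to $O(L^{-M})$ on the product of any box with any residue class modulo an ideal of norm at most $L^M$.

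\subsection*{The subgroup $V$}
Passing to a subsequence, $\mu$ converges weakly to a probability measure $\mu_\infty\leq C\lambda$ on the group $K_\infty^+\times\hat\cO^\times$. Its density is bounded, so $\mu_\infty*\mu_\infty$ has a continuous density. This is positive on a set $n_0(V_\infty\times V)$, where $V_\infty$ is a neighbourhood of $1$ and $V=\prod V_v$ is an open subgroup. Taking ratios of products of two elements of $P$ gives (1).

Now let the data of (2) be given. We may assume that $\alpha_i\in\cO$. Let $(r_i)$ be the positive real solution. Choose $j$ so large that all $r_i\in V_\infty^j$, and put $k=2j$. The density of $\mu_\infty^{*k}$ is continuous, and is positive at the three points $z_i=n_0^j(r_i,u_i)$. These satisfy $\sum\alpha_iz_i=0$.

\subsection*{Exponential sums}
Put $Y=X^k$, $\nu=\mu^{*k}$ and $e(x)=\exp(2\pi\sqrt{-1}\,\mathrm{Tr}\,x)$. Let $\mathfrak d$ be the different. On $\mathbb T=K_\infty/\mathfrak d^{-1}$ put
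\[
\Phi(\theta)=\sum_a\nu(a)e(\theta a).
\]
Let $\fM(H)$ be the set of $\theta=\xi+\beta$, where $\xi\in K/\mathfrak d^{-1}$ has order at most $H$ and $|\beta|\leq H/Y$. We claim that
\begin{equation}\label{eq:tail}
Y^d\int_{\mathbb T\setminus\fM(H)}|\Phi|^3\ll H^{-1/6}+o(1)\qquad(X\to\infty).
\end{equation}

\emph{Minor arcs.} By unique factorization $\nu(a)\ll L^kY^{-d}$, so $\int_{\mathbb T}|\Phi|^2\ll L^kY^{-d}$. Suppose that $|\Phi(\theta)|\geq L^{-k-1}$. We have
\[
\Phi(\theta)=\sum_{x,y}\mu^{*j}(x)\mu^{*j}(y)e(\theta xy).
\]
Let $\omega$ belong to an integral basis of $\cO$. Substitute $x=x_0+r\omega$ and $y=y_0+s$, with integers $1\leq r,s\leq X^j$, and average over $x_0,y_0$. We obtain coefficients $a_r,b_s$ of modulus at most $1$ with
\[
\Big|\sum_{r,s}a_rb_s\,e(\theta\omega rs)\Big|\geq YL^{-O(1)}.
\]
By Vinogradov's estimate for bilinear sums, there is a positive integer $q\leq L^{O(1)}$ such that $q\,\mathrm{Tr}(\theta\omega)$ is within $L^{O(1)}/Y$ of an integer. This holds for each $\omega$, so $\theta\in\fM(L^{M_0})$ for a constant $M_0$. The complement of $\fM(L^{M_0})$ therefore contributes $O(1/L)$ to \eqref{eq:tail}.

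\emph{A pointwise bound on the major arcs.} Let $\theta=\xi+\beta\in\fM(L^{M_0})$, with $\xi$ of order $q$. Two applications of the Cauchy--Schwarz inequality give
\[
|\Phi(\theta)|^4\ll\int e\big(\theta(x-x')(y-y')\big)\,d\sigma^{*j}(x)\,d\sigma^{*j}(x')\,d\sigma^{*j}(y)\,d\sigma^{*j}(y').
\]
By Mitsui's theorem we may replace $\sigma$ by $\lambda$, with an error smaller than any power of $L$. The integral is a mean square in the pair $y,y'$, and also in the pair $x,x'$, so it increases with the measure. Modulo $q$, the measure $\lambda^{*j}$ is at most $O(\log2q)$ times additive Haar measure on the product of a fixed box with $\cO/q$. For that measure the integral is $O(q^{-1}(1+Y|\beta|)^{-1})$. Hence, for $H\leq L^{M_0}$,
\begin{equation}\label{eq:point}
|\Phi|\ll H^{-1/5}\quad\text{on }\fM(L^{M_0})\setminus\fM(H).
\end{equation}

\emph{A mean square on the major arcs.} Let $H\leq2L^{M_0}$, and put
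\[
I=\int_{\fM(H)}|\Phi|^2,\qquad\Psi(a)=\int_{\fM(H)}\overline{\Phi(\theta)}e(\theta a)\,d\theta.
\]
Then $I=\int\Psi\,d\nu$, so $I^2\ll\int|\Psi|^2d\sigma^{*k}$. The frequencies of $|\Psi|^2$ lie in $\fM(2H^2)$. So Mitsui's theorem allows us to replace $\sigma$ by $\lambda$ again, with an error $O(Y^{-d}I)$. The function $\Psi$ extends to $\mathcal A$, and involves only primes above prime numbers $p\leq H$. By Mertens' theorem, on such functions $\lambda^{*k}$ is at most $O(\log2H)$ times additive Haar measure. Plancherel's theorem on $\mathcal A$ now gives $I^2\ll(\log2H)Y^{-d}I$. Thus $I\ll(\log2H)Y^{-d}$. Combining this with \eqref{eq:point} over dyadic ranges of $H$ proves \eqref{eq:tail}.

\subsection*{The main term}
Let $\nu_i$ be the restriction of $\nu$ to the residue class of $z_i$ modulo $\fm$. Its exponential sum $\Phi_i$ is a fixed linear combination of translates of $\Phi$ by fixed torsion points. So \eqref{eq:tail} holds for $\Phi_i(\alpha_i\theta)$, with a different implied constant. The weighted number of solutions is
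\[
\mathcal N=\sum_{\sum\alpha_ia_i=0}\nu_0(a_0)\nu_1(a_1)\nu_2(a_2)=\int_{\mathbb T}\prod_i\Phi_i(\alpha_i\theta)\,d\theta .
\]
Let $\rho$ be the image of the product of the weak limits of the $\nu_i$ under $(a_i)\mapsto\sum\alpha_ia_i\in\mathcal A$. For fixed $H$, the contribution of $\fM(H)$ to $Y^d\mathcal N$ converges to the integral of $\hat\rho$ over the corresponding compact subset of the dual of $\mathcal A$, up to a fixed positive factor. By H\"older's inequality and \eqref{eq:tail}, $\hat\rho$ is integrable. So $\rho$ has a continuous density, and $Y^d\mathcal N$ converges to a positive multiple of its value at $0$.

It remains to see that this value is positive. The limit of $\nu_i$ is at least a positive multiple of Haar measure on an open neighbourhood of $z_i$ in $K_\infty^+\times\hat\cO^\times$. We take this neighbourhood to be a product, with factor $\cO_v^\times$ for almost all $v$. Thus $\rho$ is at least a positive multiple of a product of local measures. Each of these has a density bounded below near $0$, because $(z_i)$ is a solution of the linear equation. For almost all $v$, the density is at least $1-(Nv-1)^{-2}$ everywhere on $\cO_v$. The product of these bounds converges to a positive number.

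Hence $\mathcal N>0$ for large $X$ in our sequence. For such $X$ the elements of $P\cap X\mathcal B$ are prime to $\fm$, and (2) follows.\qed

\end{document}
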